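\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}

\title{Ultrametricity of the Gibbs measure for the Hopfield model with extensively many patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Hopfield model with $N$ spins and about $\alpha N$ independent patterns, whose entries are $\pm1$ or follow another bounded centered law. We study its Gibbs measure with no perturbation added to the Hamiltonian. For every load $\alpha>0$, every positive temperature and every external field, we prove that the overlaps are asymptotically ultrametric up to signs. We also prove that the overlap of the spins and the overlap of the pattern magnetizations are strictly synchronized. The proofs go through conditional Ghirlanda--Guerra identities, which we derive from the rare sites with a very large local field and from a duality between sites and patterns.
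\end{abstract}

\section{Introduction}

The Hopfield model is a system of $N$ spins designed to store $M$ random vectors, called patterns. The $\mu$-th pattern is $(\xi_{\mu i})_{1\le i\le N}$, and in the classical model all the entries are independent uniform signs. The Gibbs measure gives a configuration $\sigma\in\{-1,1\}^N$ a weight proportional to $\exp H(\sigma)$, where:
\begin{equation}\label{eq_H}
H(\sigma)=\frac{\beta N}{2}\sum_{\mu=1}^M m_\mu(\sigma)^2+\sum_{i=1}^N(h+h'\xi_{1i})\sigma_i,
\qquad m_\mu(\sigma)=\frac1N\sum_{i=1}^N\xi_{\mu i}\sigma_i .
\end{equation}
Here $\beta>0$ is the inverse temperature, $h$ is a uniform field, and $h'$ is a field along the first pattern. Either field may vanish. We are interested in the regime where $M/N$ converges to a load $\alpha>0$.

The geometry of the Gibbs measure is described through replicas, that is, independent samples $\sigma^1,\sigma^2,\dots$ drawn for the same patterns. Two replicas have an \emph{overlap} and a \emph{pattern overlap}:
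\begin{equation*}
R_{ll'}=\frac1N\sum_{i=1}^N\sigma^l_i\sigma^{l'}_i,
\qquad
P_{ll'}=\sum_{\mu=1}^M m_\mu(\sigma^l)\,m_\mu(\sigma^{l'}).
\end{equation*}
Parisi's theory predicts that these overlaps are organized along a tree. This property is called ultrametricity.

\subsection{Literature review}

The model goes back to Pastur and Figotin \cite{PF} and to Hopfield \cite{Hop}. Its phase diagram was obtained with the replica method by Amit, Gutfreund and Sompolinsky \cite{AGS}. It contains a paramagnetic phase, a spin glass phase, and a retrieval phase in which some $m_\mu$ is of order one. Replica symmetry is predicted to break in the spin glass phase and in the coldest part of the retrieval phase. The computations made there \cite{CAG,SK,Tok} take ultrametricity as an ansatz, and the interpolation approach of \cite{AABO} also assumes a form for the overlap distribution. Rigorous descriptions of the Gibbs measure were obtained by Bovier and Gayrard \cite{BG} and by Talagrand \cite{Tal98,Tal} in regions of the parameters where replica symmetry holds.

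\medskip

Ultrametricity was first predicted for the Sherrington--Kirkpatrick (SK) model \cite{MPSTV}. Panchenko \cite{PanU} proved that it follows from the Ghirlanda--Guerra identities \cite{GG}, provided that they hold for all functions of the overlap. Those identities can be enforced in many models by adding a perturbation to the Hamiltonian, see \cite[Chapter 3]{PanB}. The perturbation preserves the limiting free energy, but it may change the Gibbs measure. Recently, Aronow and Lopatto \cite{AL} removed the perturbation for mixed even $p$-spin models, including the SK model, and identified the limit of the array of absolute overlaps. Their theorem concerns Gaussian Hamiltonians whose covariance is a function of the overlap, and \eqref{eq_H} is not of this form.

The synchronization of several overlaps was discussed in \cite{PRT} under the name of overlap equivalence. It was established for perturbed multi-species models in \cite{PanM}; see also \cite{EK} for enriched models. The Hopfield model can be written as a bipartite model with one Gaussian layer, so it is related to non-convex spin glasses. For those, the overlap was described up to a perturbation in \cite{CM}, and the free energy with centered Ising spins was found in \cite{CIM}. To our knowledge, ultrametricity of the Gibbs measure defined by \eqref{eq_H} has remained open beyond the replica symmetric regions.

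\subsection{New contribution}

All our results hold for every $\alpha>0$, $\beta>0$ and $h,h'\in\R$, and for independent pattern entries with a common bounded law of mean $0$ and variance $1$. The probability $\Prb$ averages over both the patterns and the replicas.

We first state ultrametricity. See Theorem~\ref{thm_ultra} for the corresponding statement on limit arrays.

\begin{theo}[Ultrametricity of the overlap]\label{intro_ultra}
For every $\eta>0$, we have:
\begin{equation*}
\lim_{N\to\infty}\Prb\Bigl(|R_{12}|\ge\min(|R_{13}|,|R_{23}|)-\eta\ \text{ and }\ R_{12}R_{13}R_{23}\ge-\eta\Bigr)=1 .
\end{equation*}
\end{theo}

The absolute values account for the invariance of the Gibbs measure under $\sigma\mapsto-\sigma$ when $h=h'=0$. The main step of the proof is the following conditional form of the Ghirlanda--Guerra identities, see Theorem~\ref{thm_GG}.

\begin{theo}[Conditional Ghirlanda--Guerra identities]\label{intro_GG}
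Every subsequential limit in law of the array $(R_{ll'},P_{ll'})_{l,l'\ge1}$ can be defined jointly with a random probability measure $\zeta$ on $[0,1]$ so that the following holds. For all $n\ge1$, the law of $|R_{1,n+1}|$ given $\zeta$ and $(R_{ll'},P_{ll'})_{l,l'\le n}$ is:
\begin{equation*}
\frac1n\Bigl(\zeta+\sum_{l=2}^n\delta_{|R_{1l}|}\Bigr).
\end{equation*}
\end{theo}

Our last result says that the two overlaps define exactly the same tree, see Theorem~\ref{thm_sync}. We use the convention $\sign(0)=0$.

\begin{theo}[Strict synchronization]\label{intro_sync}
In every subsequential limit of $(R_{ll'},P_{ll'})_{l,l'\ge1}$, we have almost surely:
\begin{equation*}
\sign(P_{12})=\sign(R_{12})
\quad\text{and}\quad
\sign\bigl(|P_{12}|-|P_{13}|\bigr)=\sign\bigl(|R_{12}|-|R_{13}|\bigr).
\end{equation*}
\end{theo}

\begin{remark}[On the measure $\zeta$]
By Theorem~\ref{intro_GG}, conditionally on $\zeta$, the sequence $(|R_{1l}|)_{l\ge2}$ is a P\'olya sequence in the sense of \cite{BM}. The weight of the cluster $\{|R_{1\cdot}|\ge q\}$ therefore has a Beta law with parameters $\zeta([q,1])$ and $\zeta([0,q))$, as in Parisi's theory. We do not identify $\zeta$. Nor do we prove that it is deterministic, or that the law of $R_{12}$ converges. Our proofs use no formula for the free energy, so they also apply at first-order transitions.
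\end{remark}

\begin{remark}[On the proof and the differences with the SK model]
Let $\cU$ consist of the linear functions of $\sigma^2$ whose coefficients are computed from $\sigma^1$ and the patterns. Let $\cV$ consist of the analogous linear functions of $(m_\mu(\sigma^2))_\mu$. The proof of Theorem~\ref{intro_GG} combines three facts.
\begin{enumerate}
\item[(i)] Integration by parts gives the identities for the product of an element of $\cU$ and an element of $\cV$.
\item[(ii)] The sign of an element of $\cV$ can be read in $\cU$. Indeed, a few sites receive a very large field proportional to this element, and their spins follow its sign.
\item[(iii)] In the limit, $\cU=\cV$.
\end{enumerate}
Fact (iii) allows us to iterate (ii), and thus to reach every function of $|R_{12}|$. It has no counterpart in the SK model, where both indices of a coupling are sites. For finite $N>M$, the magnetizations $m_\mu$ do not span all the linear functions of $\sigma$, so (iii) is a property of the Gibbs measure. We deduce it from an operator version of the replica equation that relates the two order parameters in \cite{AGS}.
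\end{remark}

\subsection{Organization of the paper}

Section~\ref{sec_def} introduces the observables and their limit. We prove the Ghirlanda--Guerra identities in Section~\ref{sec_GG} and ultrametricity in Section~\ref{sec_ultra}. Section~\ref{sec_sync} treats the pattern overlap. Two technical lemmas are proved in Appendix~\ref{app}.

\section{Definition of the observables and notations}\label{sec_def}

\subsection{Basic assumption}

The following assumption is in force throughout.

\begin{assumption}[Bounded patterns and positive load]
The variables $\xi_{\mu i}$ are independent, with a common bounded law of mean $0$ and variance $1$ that does not depend on $N$. Moreover, $M/N\to\alpha\in(0,\infty)$.
\end{assumption}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. Let $A$ be the $M\times N$ matrix $(\xi_{\mu i}/\sqrt N)$. The first term of $H(\sigma)$ is then $\beta|A\sigma|^2/2$, and $P_{ll'}=N^{-1}A\sigma^l\cdot A\sigma^{l'}$.

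By \cite[Theorem 4.4.5]{Ver}, a given $k\times k'$ submatrix of $(\xi_{\mu i})$ has norm at most $C(\sqrt k+\sqrt{k'}+t)$ with probability at least $1-2e^{-t^2}$. In particular, there is a constant $\Lambda$ such that $\Prb(\|A\|>\Lambda)\le2e^{-N}$. We discard this event without comment when we integrate quantities bounded by a power of $N$. Constants denoted by $C$ never depend on $N$.

\subsection{Probes and observables}

We attach to each site $i$ a label $\omega_i$, and to each pattern $\mu$ a label $\omega'_\mu$. Each label is an infinite sequence of uniform variables on $[0,1]$. All these variables are independent of each other, of the patterns and of the replicas.

The following vectors are built like the iterates of approximate message passing \cite{Bol,BaM}.

\begin{defin}[Probes]
\emph{Site probes} $u=u(A,\sigma)\in\R^N$ and \emph{pattern probes} $v=v(A,\sigma)\in\R^M$ are the vectors obtained by finitely many applications of the rules:
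\begin{equation*}
u_i=\varphi\bigl(\omega_i,\sigma_i,(A^tv^1)_i,\dots,(A^tv^k)_i\bigr),
\qquad
v_\mu=\varphi\bigl(\omega'_\mu,(Au^1)_\mu,\dots,(Au^k)_\mu\bigr).
\end{equation*}
Here $k\ge0$, and the $u^j$ and $v^j$ are site and pattern probes already constructed. At each step, $\varphi$ is a bounded measurable function that does not depend on $N$, uses finitely many coordinates of the label, and is uniformly Lipschitz in its last $k$ arguments.
\end{defin}

The probes of each kind form a vector space, and $\sigma$ is a site probe. We usually omit the argument $A$.

\begin{defin}[Observables and kernels]
The \emph{observables} with indices $l,l'$, possibly equal, are $P_{ll'}$ and the variables:
\begin{equation*}
N^{-1}u(\sigma^l)\cdot u'(\sigma^{l'}),\qquad
N^{-1}v(\sigma^l)\cdot v'(\sigma^{l'}),\qquad
N^{-1}v(\sigma^l)\cdot Au(\sigma^{l'}),
\end{equation*}
where $u,u'$ are site probes and $v,v'$ are pattern probes. The \emph{kernels} of $u$ and $v$ are the observables:
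\begin{equation*}
K^u_{ll'}=N^{-1}u(\sigma^l)\cdot\sigma^{l'},
\qquad
K^v_{ll'}=N^{-1}v(\sigma^l)\cdot A\sigma^{l'}.
\end{equation*}
\end{defin}

Each observable is bounded by a constant when $\|A\|\le\Lambda$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Stability]\label{lem_stab}
Let $w$ be a probe, let $I$ be a set of sites and $J$ a set of patterns, and put $k=\#I+\#J$. Let $A$ and $A'$ be matrices whose norms are bounded by a fixed constant.
\begin{enumerate}
\item[(i)] If $A$ and $A'$ agree outside the columns in $I$ and the rows in $J$, and $\sigma=\sigma'$ outside $I$, then $|w(A,\sigma)-w(A',\sigma')|\le C\sqrt k$.
\item[(ii)] If $A$ and $A'$ agree outside the block $J\times I$, then $|w(A,\sigma)-w(A',\sigma)|\le C\|A-A'\|\sqrt k$.
\end{enumerate}
Consequently, an observable changes by $O(N^{-1/2})$ when one column and the spins at the corresponding site are modified. It changes by $O(N^{-1})$ when one entry is modified by $O(N^{-1/2})$.
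\end{lemma}

A \emph{window} of density $\eps\in(0,1]$ is the set of sites, or of patterns, for which a given coordinate of the label is at most $\eps$. It is \emph{fresh} if this coordinate is not used by the probes under consideration. The product of a probe with the indicator of a window is a probe.

Let $I$ and $J$ be windows, and let $\tilde A$ be $A$ with the block $J\times I$ set to zero. We have $\tilde Au=Au-\ind_JA(\ind_Iu)$, and a similar formula for $\tilde A^tv$. By induction, $w(\tilde A,\sigma)$ is a probe whenever $w$ is.

\subsection{The limit array}

Fix a subsequence along which $(R_{ll'},P_{ll'})_{l,l'\ge1}$ converges in law, and a free ultrafilter on this subsequence. By tightness, the joint law of any finite family of observables converges along the ultrafilter. Kolmogorov's extension theorem realizes these limits on one probability space, and we keep the same notation for them.

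Each limit observable is bounded, and their joint law is invariant under finite permutations of the replica indices. Let $\cF_n$ be generated by the observables with indices at most $n$. A \emph{test function} for $\cF_n$ is a bounded Lipschitz function of finitely many of them. Test functions are dense in $L^2(\cF_n)$. For an $\cF_2$-measurable variable $F_{12}$ and $l\ne l'$, we write $F_{ll'}$ for the variable obtained by relabeling $(1,2)$ as $(l,l')$.

If $I$ and $J$ are fresh windows of density $\eps$, then in the limit we have:
\begin{equation}\label{eq_window}
K^{\eps^{-1}\ind_Iu}=K^u
\quad\text{and}\quad
K^{\eps^{-1}\ind_Jv}=K^v .
\end{equation}
Indeed, given everything except the window, each difference is centered with variance at most $C/(\eps N)$.

In the retrieval phase, a few coordinates of $A\sigma$ carry a positive fraction of its norm. We remove them by truncation. For an integer $D\ge1$, set $\chi_D(t)=D\tanh(t/D)$, and set $\chi_\infty(t)=t$. We have:
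\begin{equation}\label{eq_chi}
|t-\chi_D(t)|\le t^2/D,
\qquad
0\le1-\chi_D'(t)\le t^2/D^2 .
\end{equation}

\begin{lemma}[Removing the truncation]\label{lem_trunc}
Let $u$ be a site probe and $J$ a pattern window. For $(D,D')\ne(\infty,\infty)$, let $B(D,D')$ be the limit of the observable:
\begin{equation*}
N^{-1}\sum_{\mu\in J}\chi_D\bigl((Au(\sigma^l))_\mu\bigr)\,\chi_{D'}\bigl((A\sigma^{l'})_\mu\bigr).
\end{equation*}
As $D\to\infty$, the variables $B(D,D)$, $B(D,\infty)$ and $B(\infty,D)$ converge almost surely and boundedly to the same limit.
\end{lemma}

\begin{proof}
The limit of $N^{-1}|\chi_D(Au(\sigma^l))|^2$ is nondecreasing and bounded in $D$, and the same holds with $\sigma^{l'}$ in place of $u(\sigma^l)$. For $E\ge D$, we have $(\chi_E-\chi_D)^2\le\chi_E^2-\chi_D^2$. By the Cauchy--Schwarz inequality, $B(D,D')$ is thus bounded, and it is Cauchy as $D,D'\to\infty$ through finite values. Finally, \eqref{eq_chi} gives $|B(D,\infty)-B(D,D')|\le CD/D'$. Hence $B(D,\infty)=\lim_{D'}B(D,D')$, and similarly for $B(\infty,D)$.
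\end{proof}

When $u=\sigma$ and $J$ contains all the patterns, we denote this limit by $Q_{ll'}$. The array $Q$ is bounded and symmetric.

\subsection{Integration by parts}

The following lemma is an approximate integration by parts of the kind used in \cite{CH}. Its proof is postponed to Appendix~\ref{app}.

\begin{lemma}[Integration by parts]\label{lem_ibp}
Let $j,k\le n$, let $u=u(\sigma^j)$ be a site probe, and let $v=v(\sigma^k)$ be a pattern probe. Assume that each product $v_\mu u_i$ is twice continuously differentiable in the entry $A_{\mu i}$, with both derivatives bounded by a constant. Assume also that
\begin{equation*}
Y=N^{-2}\sum_{\mu,i}\frac{\partial(v_\mu u_i)}{\partial A_{\mu i}}
\end{equation*}
is a polynomial in finitely many observables with indices at most $n$. Put $X=N^{-1}v\cdot Au$ and $Z_l=K^u_{jl}K^v_{kl}$. Then, in the limit, we have almost surely:
\begin{equation*}
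X=Y+\beta\Bigl(\sum_{l=1}^nZ_l-n\,\E[Z_{n+1}\mid\cF_n]\Bigr).
\end{equation*}
\end{lemma}

\section{The Ghirlanda--Guerra identities}\label{sec_GG}

In this section, we prove facts (i), (iii) and (ii) of the introduction, in this order, and then we combine them.

Let $\cU$ be the closed linear span in $L^2(\cF_2)$ of the variables $gK^u_{12}$, where $g\in L^\infty(\cF_1)$ and $u$ is a site probe. Define $\cV$ in the same way with pattern probes. We have $R_{12}\in\cU$ and $Q_{12}\in\cV$. If $v$ is a pattern probe and $u=\chi_D(A^tv)$, then \eqref{eq_chi} gives $|K^u-K^v|\le C/D$. Therefore:
\begin{equation}\label{eq_incl}
\cV\subset\cU .
\end{equation}

Let $\cG$ be the set of variables $Z_{12}\in L^1(\cF_2)$ such that, for all $n\ge1$:
\begin{equation}\label{eq_GG}
n\,\E[Z_{1,n+1}\mid\cF_n]=\E[Z_{12}\mid\cF_1]+\sum_{l=2}^nZ_{1l}.
\end{equation}
It is a closed subspace of $L^1(\cF_2)$. It contains the constants and is stable under multiplication by $L^\infty(\cF_1)$.

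\subsection{The identities for products of kernels}

\begin{prop}[Products of kernels]\label{prop_prod}
If $F\in\cU$ and $F'\in\cV$, then $FF'\in\cG$.
\end{prop}

\begin{proof}
It suffices to treat $F=K^u_{12}$ and $F'=K^v_{12}$. Take fresh windows $I$ and $J$ of density $\eps$, and let $\tilde A$ be $A$ with the block $J\times I$ set to zero. Define the probes:
\begin{equation*}
\tilde u=\eps^{-1}\ind_I\,u(\tilde A,\sigma),
\qquad
\tilde v=\eps^{-1}\ind_J\,v(\tilde A,\sigma).
\end{equation*}
The product $\tilde v_\mu\tilde u_i$ never depends on $A_{\mu i}$. So Lemma~\ref{lem_ibp} applies with $j=k=1$ and $Y=0$. Subtracting its case $n=1$ from its general case shows that $K^{\tilde u}_{12}K^{\tilde v}_{12}\in\cG$.

With probability tending to one, $\|A-\tilde A\|\le C\sqrt\eps$. Lemma~\ref{lem_stab}(ii) then shows that replacing $A$ by $\tilde A$ moves $u$ and $v$ by at most $C\eps\sqrt N$. It follows that:
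\begin{equation*}
\bigl|K^{\tilde u}_{12}-K^{\eps^{-1}\ind_Iu}_{12}\bigr|\le CN^{-1/2}|\ind_I\sigma^2|,
\qquad
\bigl|K^{\tilde v}_{12}-K^{\eps^{-1}\ind_Jv}_{12}\bigr|\le CN^{-1/2}|\ind_JA\sigma^2| .
\end{equation*}
The windows are independent of $(A,\sigma^2)$, so both upper bounds have second moment at most $C\eps$, with $C$ independent of $\eps$. By \eqref{eq_window}, $K^{\tilde u}_{12}K^{\tilde v}_{12}$ converges to $FF'$ in $L^1$ as $\eps\to0$.
\end{proof}

\subsection{Duality between sites and patterns}

Let $\mathbb K=L^2(\cF_1)\times L^2(\cF_2)$, whose elements we write $F=(F_{11},F_{12})$. We view $R$, $Q$ and the kernels as elements of $\mathbb K$. For $Z\in\{R,Q\}$, define $F\star Z\in\mathbb K$ by:
\begin{equation*}
(F\star Z)_{1n}=\sum_{l=1}^nF_{1l}Z_{nl}-n\,\E[F_{1,n+1}Z_{n,n+1}\mid\cF_n],
\qquad n\in\{1,2\}.
\end{equation*}
This operation plays the role of the product of replica matrices in the physics literature. The map $F\mapsto F\star Z$ is bounded, and it commutes with multiplication by $L^\infty(\cF_1)$. The element $\mathbb I=(1,0)$ satisfies $\mathbb I\star Z=Z$.

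We equip $\mathbb K$ with the indefinite bilinear form $[F,G]=\E[F_{11}G_{11}]-\E[F_{12}G_{12}]$. Expanding the definitions gives:
\begin{equation*}
[F\star Z,G]=\E\bigl[F_{11}Z_{11}G_{11}-F_{12}Z_{12}G_{11}-F_{11}Z_{12}G_{12}-F_{12}Z_{22}G_{12}+2F_{13}Z_{23}G_{12}\bigr].
\end{equation*}
Exchanging the replicas $2$ and $3$ in the last term, we obtain:
\begin{equation}\label{eq_sym}
[F\star Z,G]=[F,G\star Z].
\end{equation}

Set $\mathbb U=L^2(\cF_1)\times\cU$ and $\mathbb V=L^2(\cF_1)\times\cV$, and define two bounded operators on $\mathbb K$:
\begin{equation*}
\Phi F=\alpha F+\beta\,F\star Q,
\qquad
\Psi F=F-\beta\,F\star R .
\end{equation*}

\begin{lemma}[Replica equation for the kernels]\label{lem_replica}
For every $F\in\mathbb U$, we have $\Phi F\in\mathbb V$ and $\Psi\Phi F=\alpha F$.
\end{lemma}

\begin{proof}
The space $\mathbb U$ is the closed span of the elements $gK^u$ and $g\mathbb I$ with $g\in L^\infty(\cF_1)$. It is thus enough to consider $F=K^u$ and $F=\mathbb I$.

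\medskip
\textbf{Step 1: The case $F=K^u$.}
Let $J$ be a fresh pattern window of density $\eps$. Let $\tilde u$ be the probe $u$ computed with the rows in $J$ set to zero. By Lemma~\ref{lem_stab}(i), $|K^{\tilde u}-K^u|\le C\sqrt\eps$. Since $\Phi$ and $\Psi$ are bounded, we may replace $u$ by $\tilde u$.

For $n\in\{1,2\}$, let $T_{1n}$ be $\eps^{-1}$ times the limit given by Lemma~\ref{lem_trunc} for $\tilde u$, $J$ and the indices $(1,n)$. We compute $T$ in two ways.

First, put $v=\eps^{-1}\ind_J\chi_D(A\tilde u)$. Then $K^v\to T$ as $D\to\infty$, so $T\in\mathbb V$. Apply Lemma~\ref{lem_ibp} to the pattern probe $v(\sigma^1)$ and the site probe $\sigma^n$. As $\tilde u$ does not depend on the rows in $J$, the lemma applies with:
\begin{equation*}
Y=\Bigl(\frac1{\eps N}\sum_{\mu\in J}\chi_D'\bigl((A\tilde u(\sigma^1))_\mu\bigr)\Bigr)K^{\tilde u}_{1n}.
\end{equation*}
By \eqref{eq_chi}, the limit of the first factor is $\alpha+O(\eps^{-1}D^{-2})$. Letting $D\to\infty$, we get:
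\begin{equation}\label{eq_T1}
T=\alpha K^{\tilde u}+\beta\,T\star R .
\end{equation}

Second, put $v'=\eps^{-1}\ind_J\chi_D(A\sigma)$, and apply Lemma~\ref{lem_ibp} to $v'(\sigma^n)$ and $\tilde u(\sigma^1)$. As $D\to\infty$, we have $X\to T_{1n}$ by Lemma~\ref{lem_trunc}, and $Y\to\alpha K^{\tilde u}_{1n}$ as above. Moreover, $K^{v'}\to Q$ by \eqref{eq_window}. Hence:
\begin{equation}\label{eq_T2}
T=\alpha K^{\tilde u}+\beta\,K^{\tilde u}\star Q .
\end{equation}
Equation \eqref{eq_T2} says that $\Phi K^{\tilde u}=T\in\mathbb V$, and \eqref{eq_T1} says that $\Psi T=\alpha K^{\tilde u}$.

\medskip
\textbf{Step 2: The case $F=\mathbb I$.}
For $u=\sigma$, we have $\tilde u=\sigma$ and $T=Q$, so \eqref{eq_T1} reads $\Psi Q=\alpha R$. Now $\Phi\mathbb I=\alpha\mathbb I+\beta Q$ belongs to $\mathbb V$, and:
\begin{equation*}
\Psi\Phi\mathbb I=\alpha(\mathbb I-\beta R)+\alpha\beta R=\alpha\mathbb I.\qedhere
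\end{equation*}
\end{proof}

When the arrays are deterministic with $R_{12}=q$, the equation $\Psi Q=\alpha R$ gives $Q_{12}=\alpha q/(1-\beta(1-q))^2$. This is the replica symmetric relation of \cite{AGS}.

\begin{prop}[Duality]\label{prop_dual}
We have $\cU=\cV$.
\end{prop}

\begin{proof}
By \eqref{eq_incl}, it suffices to show that an element $F_{12}\in\cU$ orthogonal to $\cV$ is zero. Put $F=(0,F_{12})$. For every $G\in\mathbb U$, \eqref{eq_sym} and Lemma~\ref{lem_replica} give:
\begin{equation*}
[\Phi F,G]=[F,\Phi G]=-\E\bigl[F_{12}(\Phi G)_{12}\bigr]=0 .
\end{equation*}
Since $\Phi F\in\mathbb V\subset\mathbb U$, we may take $G=((\Phi F)_{11},-(\Phi F)_{12})$. This yields $\Phi F=0$. Hence $\alpha F=\Psi\Phi F=0$, and $F=0$ because $\alpha>0$.
\end{proof}

\subsection{Sites with a large local field}

\begin{prop}[Sign of a kernel]\label{prop_sign}
For every $K\in\cV$, there exists $S\in\cU$ such that $|S|\le1$ and $S=\sign(K)$ almost surely on $\{K\ne0\}$.
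\end{prop}

\begin{proof}
We will use the following observation twice. Suppose that elements of $\cU$ bounded by $1$ converge almost surely to $\sign(K)$ on $\{K\ne0\}$. Then any weak limit point of this sequence in $L^2$ is a suitable $S$.

In the first three steps, $K=K^v_{12}$ for a pattern probe $v$. We write:
\begin{equation*}
y=A^tv(\sigma^1),\qquad s=N^{-1}|v(\sigma^1)|^2.
\end{equation*}

\textbf{Step 1: The conditional law of one column.}
Fix a site $i$. Let $a$ be the $i$-th column of $A$, and let $A^\circ$ be $A$ with this column set to zero. Let $\mathcal C_i$ be generated by the labels, $A^\circ$, and the spins $\sigma^1_j,\sigma^2_j$ for $j\ne i$. We work on the event $\{\|A^\circ\|\le\Lambda\}\in\mathcal C_i$. We can write:
\begin{equation*}
H(\sigma)=H^\circ(\sigma)+\sigma_iz(\sigma)+\beta|a|^2/2,
\qquad z(\sigma)=\beta\,a\cdot A^\circ\sigma+h+h'\xi_{1i},
\end{equation*}
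where $H^\circ$ depends neither on $a$ nor on $\sigma_i$. Denote by $\langle\cdot\rangle_\circ$ the Gibbs average for $H^\circ$.

Let $\E_0$ integrate $a$ under its original law, and $\sigma^1_i,\sigma^2_i$ as independent uniform signs. With respect to this law, the density of $(a,\sigma^1_i,\sigma^2_i)$ given $\mathcal C_i$ is proportional to:
\begin{equation*}
\rho=\exp\bigl(\sigma^1_iz(\sigma^1)+\sigma^2_iz(\sigma^2)\bigr)\big/\langle\cosh z\rangle_\circ^2 .
\end{equation*}
Since $|A^\circ\sigma|\le\Lambda\sqrt N$, the variables $z(\sigma)$ are uniformly sub-Gaussian under $\E_0$. Using $\cosh\ge1$ and Jensen's inequality, we see that every positive or negative moment of $\rho$ is bounded uniformly in $N$. By H\"older's inequality, for $p\in(1,2]$ and any variable $w\ge0$ depending on $\mathcal C_i$ and $(a,\sigma^1_i,\sigma^2_i)$, we have:
\begin{equation}\label{eq_holder}
C_p^{-1}\,\E_0[w^{1/p}]^{p}\le\E[w\mid\mathcal C_i]\le C_p\,\E_0[w^p]^{1/p}.
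\end{equation}

The vectors $v^\circ=v(A^\circ,\sigma^1)$ and $x=A^\circ\sigma^2$ are $\mathcal C_i$-measurable. By Lemma~\ref{lem_stab}, we have $|y_i-a\cdot v^\circ|\le C$. Moreover, $s^\circ=|v^\circ|^2/N$ and $K^\circ=v^\circ\cdot x/N$ are within $O(N^{-1/2})$ of $s$ and $K$.

The function $\psi(t)=\log\E[e^{t\xi_{11}}]$ has a bounded second derivative. Near zero, $\psi(t)=t^2/2+O(|t|^3)$ and $\psi'(t)=t+O(t^2)$. For fixed $t>0$ and $\kappa\in[0,1]$, we expand $\psi$ around the points $tv^\circ_\mu/\sqrt N$. Since $|x|^2$ and $\sum_\mu|x_\mu|$ are at most $CN$, we obtain:
\begin{equation}\label{eq_mgf}
\log\E_0\bigl[e^{t\,a\cdot(v^\circ-\kappa\beta x)}\bigr]
\le t^2\Bigl(\frac{s^\circ}2-\kappa\beta K^\circ+C_0\kappa^2\Bigr)+o(1),
\end{equation}
where $C_0$ depends neither on $t$ nor on $\kappa$.

\medskip
\textbf{Step 2: Weighted averages of the spins.}
For integers $L,D\ge1$, consider the site probe $u_i=\min(e^{Ly_i},D)$. The limits of the observables $N^{-1}\sum_iu_i\ind_{\{\sigma^2_i=\pm1\}}$ are nondecreasing in $D$. Let $W_L^\pm$ be their limits as $D\to\infty$. The sum $W_L=W_L^++W_L^-$ is $\cF_1$-measurable. We claim that, for $r>0$ and $\kappa\in(0,1]$, almost surely:
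\begin{gather}
e^{-CL}\exp\Bigl(\frac{sL^2}{2p}\Bigr)\le W_L\le e^{CL}\exp\Bigl(\frac{psL^2}2\Bigr),\label{eq_W}\\
W_L^-\le e^{-2rL}W_L+e^{CL}\exp\Bigl(pL^2\Bigl(\frac s2-\kappa\beta K+C_0\kappa^2\Bigr)+\kappa rL^2\Bigr),\label{eq_Wm}
\end{gather}
where $C$ may depend on $p$ but not on $L$.

We first bound the conditional expectations given $\mathcal C_i$. The upper bound on $\E[u_i\mid\mathcal C_i]$ follows from \eqref{eq_holder} and from \eqref{eq_mgf} with $t=pL$ and $\kappa=0$. For the lower bound, note that $a\cdot v^\circ$ is under $\E_0$ a sum of independent centered terms of size $O(N^{-1/2})$. So \eqref{eq_holder} and Lindeberg's theorem give:
\begin{equation*}
\E[u_i\mid\mathcal C_i]\ge e^{-CL}\,\E_\gamma\bigl[\min(e^{L\sqrt{s^\circ}\gamma},D)^{1/p}\bigr]^p-o(1),
\end{equation*}
where $\E_\gamma$ integrates a standard Gaussian variable $\gamma$. Next, we have:
\begin{equation*}
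u_i\ind_{\{\sigma^2_i=-1\}}\le u_i\ind_{\{\sigma^2_i=-1,\ z(\sigma^2)>rL\}}+\exp\bigl(Ly_i+\kappa L(rL-z(\sigma^2))\bigr).
\end{equation*}
Given all the other variables, $\sigma^2_i=-1$ has probability at most $e^{-2z(\sigma^2)}$, and $u_i$ does not depend on $\sigma^2_i$. The first term therefore has conditional expectation at most $e^{-2rL}\E[u_i\mid\mathcal C_i]$. The second term is bounded with \eqref{eq_holder} and \eqref{eq_mgf}.

Now let $f\ge0$ be a test function for $\cF_2$. By Lemma~\ref{lem_stab}, for each $i$ it is within $O(N^{-1/2})$ of a nonnegative $\mathcal C_i$-measurable variable. As $u_i\le D$, we can integrate the three bounds against $f$, average over $i$, and pass to the limit in $N$. Since $f$ is arbitrary, the resulting inequalities hold almost surely. Letting $D\to\infty$ proves \eqref{eq_W} and \eqref{eq_Wm}.

\medskip
\textbf{Step 3: Letting $L$ tend to infinity.}
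By \eqref{eq_W}, $W_L$ and $1/W_L$ belong to $L^\infty(\cF_1)$. The difference $W_L^+-W_L^-$ is the bounded limit of $K^u_{12}$ as $D\to\infty$. Hence $S_L=(W_L^+-W_L^-)/W_L$ belongs to $\cU$, and $|S_L|\le1$.

Fix $\eta>0$. Take $r=\beta\eta/4$, and $\kappa$ such that $C_0\kappa\le\beta\eta/4$. On $\{K\ge\eta\}$, we get:
\begin{equation*}
\frac{W_L^-}{W_L}\le e^{-2rL}+e^{2CL}\exp\Bigl(\frac{L^2}2\bigl(s(p-p^{-1})-\kappa\beta\eta\bigr)\Bigr).
\end{equation*}
Since $s$ is bounded, this tends to zero as $L\to\infty$ if $p$ is close enough to $1$. Thus $S_L\to1$ almost surely on $\{K>0\}$. Reversing the signs of $z(\sigma^2)$ and $\sigma^2_i$ in the argument gives $S_L\to-1$ on $\{K<0\}$. This proves the proposition for $K=K^v_{12}$.

\medskip
\textbf{Step 4: The general case.}
Consider the finite sums $\sum_j\ind_{E_j}K^{v_j}_{12}$, where $(E_j)$ is an $\cF_1$-measurable partition. They are dense in $\cV$, because the pattern probes form a vector space. For such a sum, we take $S=\sum_j\ind_{E_j}S_j$ with $S_j$ given by Step 3. A general $K\in\cV$ is an almost sure limit of such sums, and the associated variables $S$ converge to $\sign(K)$ on $\{K\ne0\}$. We conclude with the initial observation.
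\end{proof}

\subsection{The identities for all functions of the overlap}

Let $\zeta$ be the conditional law of $|R_{12}|$ given $\cF_1$. The following statement implies Theorem~\ref{intro_GG}.

\begin{theo}[Conditional Ghirlanda--Guerra identities]\label{thm_GG}
For all $n\ge1$ and all Borel sets $B\subset[0,1]$, we have almost surely:
\begin{equation*}
\Prb\bigl(|R_{1,n+1}|\in B\bigm|\cF_n\bigr)=\frac1n\Bigl(\zeta(B)+\sum_{l=2}^n\ind_{\{|R_{1l}|\in B\}}\Bigr).
\end{equation*}
\end{theo}

\begin{proof}
By Proposition~\ref{prop_dual}, we have $R_{12}\in\cV$. Let $S_0$ be given by Proposition~\ref{prop_sign} for $K=R_{12}$. Let $q>0$ not be an atom of $|R_{12}|$. Proposition~\ref{prop_dual} also gives $R_{12}-qS_0\in\cV$, and we let $S_q$ be given by Proposition~\ref{prop_sign} for this variable. Almost surely, we have:
\begin{equation*}
R_{12}S_0=|R_{12}|,
\qquad
R_{12}S_q=|R_{12}|\,\sign(|R_{12}|-q).
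\end{equation*}
By Proposition~\ref{prop_prod}, both variables belong to $\cG$. So does their average $|R_{12}|\ind_{\{|R_{12}|>q\}}$.

Taking linear combinations and limits, $\cG$ contains $\varphi(|R_{12}|)$ for every continuous $\varphi$ that vanishes near $0$. As $\cG$ is closed and contains the constants, the same holds for every continuous $\varphi$, and then for every bounded Borel $\varphi$. The theorem is \eqref{eq_GG} with $\varphi=\ind_B$.
\end{proof}

\section{Ultrametricity of the overlap}\label{sec_ultra}

We follow the strategy of Panchenko \cite{PanU}, which consists in duplicating replicas and then taking barycenters. His theorem does not apply directly, because $\zeta$ is random and attached to the first replica. We obtain the duplication from an urn computation, similar to the one behind Talagrand's positivity principle \cite{Tal}.

\subsection{Duplication of a replica}

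Fix a finite list of arrays of observables that contains $R$ and $P$. Let $\cS_n$ be the support of the joint law of their entries with indices at most $n$. These sets are compact, invariant under permutations, and consistent under restriction. For $x\in\cS_n$, we denote by $r$ and $p$ its components corresponding to $R$ and $P$. In the order of symmetric matrices, we have:
\begin{equation}\label{eq_psd}
0\le p\le\Lambda^2r,
\end{equation}
since this closed condition holds for finite $N$ when $\|A\|\le\Lambda$.

\begin{lemma}[Duplication]\label{lem_dup}
Let $n\ge2$. Every $x\in\cS_n$ extends to a point of $\cS_{n+1}$ such that:
\begin{equation*}
x_{n+1,l}=x_{1l}\ \text{ and }\ x_{l,n+1}=x_{l1}\ \text{ for }2\le l\le n,
\qquad
|r_{1,n+1}|\in\{|r_{12}|,\dots,|r_{1n}|\}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\eta>0$. Let $\Omega$ be the event that all the entries with indices at most $n$ are at distance less than $\eta$ from those of $x$. It has positive probability. For $j=1$ or $j>n$, let $E_j$ be the event that the entries $(j,l)$ and $(l,j)$ are at distance less than $\eta$ from $x_{1l}$ and $x_{l1}$, for all $2\le l\le n$. For $j\ge2$, let $O_j$ be the event that $|R_{1j}|$ is at distance less than $\eta$ from $\{|r_{12}|,\dots,|r_{1n}|\}$. Note that $\Omega\subset E_1\cap O_2\cap\dots\cap O_n$.

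By compactness, it suffices to show that $\Prb(\Omega\cap E_{n+1}\cap O_{n+1})>0$ for every $\eta$. Suppose that this probability is zero. By exchangeability, $\Omega\cap O_j\subset E_j^c$ up to a null set, for all $j>n$.

On $O_2\cap\dots\cap O_j$, Theorem~\ref{thm_GG} gives $\Prb(O_{j+1}\mid\cF_j)\ge1-1/j$. Hence, for $k>n$:
\begin{equation*}
\Prb(E_1\cap E_{n+1}^c\cap\dots\cap E_k^c)\ge\Prb(\Omega\cap O_{n+1}\cap\dots\cap O_k)\ge\Prb(\Omega)\,\frac{n-1}{k-1}.
\end{equation*}
Exchanging the replicas $1$ and $k+1$, the left-hand side equals $\Prb(E_{n+1}^c\cap\dots\cap E_k^c\cap E_{k+1})$. These last events are disjoint as $k$ varies, whereas the lower bounds are not summable. This is a contradiction.
\end{proof}

\subsection{The shape of a triangle}\label{sec_triangle}

Let $x\in\cS_3$. By repeated use of Lemma~\ref{lem_dup}, we can replace each index $j\in\{1,2,3\}$ by an arbitrarily large group of indices while staying in the support. The entries between two groups $j\ne k$ all equal $x_{jk}$. By induction, the overlaps between distinct members of group $j$ belong to the finite set $\{\pm r_{jk}:k\ne j\}$.

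By Ramsey's theorem, we can keep $m$ members in each group so that the overlaps inside group $j$ all take one value $d_j$. Along a subsequence in $m$, the triple $(d_1,d_2,d_3)$ is constant. We now average the matrices in \eqref{eq_psd} over the groups and let $m\to\infty$ along a further subsequence. We obtain $3\times3$ matrices $\bar r$ and $\bar p$ that have the same off-diagonal entries as $r$ and $p$, and satisfy:
\begin{equation}\label{eq_bar}
0\le\bar p\le\Lambda^2\bar r,
\qquad
\bar r_{jj}=d_j\in\{|r_{jk}|:k\ne j\}.
\end{equation}
For the last assertion, we used that $d_j\ge0$ because $\bar r$ is positive semidefinite.

Given signs $\eps_1,\eps_3$, and with $\eps_2=1$, we say that a triangle is in \emph{standard form} if:
\begin{equation*}
\eps_1r_{12}=\eps_1\eps_3r_{13}=a,\qquad\eps_3r_{23}=c,\qquad0\le a\le c .
\end{equation*}
Applying these signs means multiplying each entry $(j,k)$ by $\eps_j\eps_k$. This operation preserves \eqref{eq_bar}.

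\begin{theo}[Ultrametricity of the overlap]\label{thm_ultra}
Almost surely, the triangle $(R_{ll'})_{l,l'\le3}$ is in standard form for some ordering of the three replicas and some choice of signs.
\end{theo}

\begin{proof}
Let $x\in\cS_3$. By \eqref{eq_bar}, each vertex $j$ selects an adjacent edge whose absolute overlap is $d_j$. Suppose that no edge is selected twice. Up to reordering, we then have $d_1=|r_{12}|$, $d_2=|r_{23}|$ and $d_3=|r_{31}|$. The $2\times2$ principal minors of $\bar r$ give $d_1\le d_2\le d_3\le d_1$, so the three values are equal. In all cases, we can therefore assume that $d_2=d_3=|r_{23}|$.

Apply a sign to the index $3$ so that $r_{23}=c\ge0$. The vector $e_2-e_3$ is then in the null space of $\bar r$, and thus $r_{12}=r_{13}$. Apply a sign to the index $1$ so that this common value $a$ is nonnegative. We have $d_1=a$, and the minor inequality $a^2\le ac$ gives $a\le c$.
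\end{proof}

A triangle in standard form satisfies both inequalities of Theorem~\ref{intro_ultra} with $\eta=0$, for every ordering of its vertices. The convergent subsequence was arbitrary, so Theorem~\ref{intro_ultra} follows.

\section{Extension to the pattern overlap}\label{sec_sync}

In this section, we show that $P$ has the same shape as $R$ on every triangle. Together with Theorem~\ref{thm_ultra}, the next statement implies Theorem~\ref{intro_sync}.

\begin{theo}[Strict synchronization]\label{thm_sync}
Almost surely, if $(R_{ll'})_{l,l'\le3}$ is in standard form with signs $\eps_1,\eps_3$ and values $a\le c$, then:
\begin{equation*}
\eps_1P_{12}=\eps_1\eps_3P_{13}=a',\qquad\eps_3P_{23}=c',\qquad0\le a'\le c' .
\end{equation*}
Moreover, $a'=0$ if and only if $a=0$, and $a'=c'$ if and only if $a=c$.
\end{theo}

\begin{proof}
\textbf{Step 1: From the overlap to the pattern overlap.}
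Let $x\in\cS_3$ be in standard form. We use the construction of Section~\ref{sec_triangle}, and we apply the signs to $r$, $p$, $\bar r$ and $\bar p$. By \eqref{eq_bar}, we have $d_1=a$, $d_2,d_3\le c$ and $d_2d_3\ge c^2$. So the diagonal of $\bar r$ is $(a,c,c)$.

The null space of $\bar r$ is contained in that of $\bar p$. It contains $e_2-e_3$, which gives:
\begin{equation*}
p_{12}=p_{13}=:a',\qquad\bar p_{22}=\bar p_{33}=p_{23}=:c'.
\end{equation*}
If $a=0$, it also contains $e_1$, so $a'=0$. If $a=c$, it also contains $e_1-e_2$, so $a'=c'$.

Two members of group $1$ and one member of group $2$ form a point of $\cS_3$. Once the signs are applied, its three overlaps equal $a$. By the case $a=c$ just treated, its three pattern overlaps are equal. Averaging over group $1$ gives $\bar p_{11}=a'$. Since $\bar p$ is positive semidefinite, we conclude that $0\le a'\le c'$.

\medskip
\textbf{Step 2: From the pattern overlap to the overlap.}
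Let $v$ be a pattern probe, and add $K^v$ to the list of arrays. For real coefficients $\lambda_l$, the Cauchy--Schwarz inequality gives:
\begin{equation*}
\Bigl|\sum_l\lambda_lK^v_{jl}\Bigr|^2\le C\sum_{l,l'}\lambda_l\lambda_{l'}P_{ll'} .
\end{equation*}
This closed condition also holds on the supports. Take $j$ in group $2$. Take $\lambda_l=\eps_1/m$ on group $1$, $\lambda_l=0$ on group $2$, and either $\lambda_l=0$ or $\lambda_l=-\eps_3/m$ on group $3$. Letting $m\to\infty$, we find that, almost surely on the event that the triangle is in standard form with signs $\eps_1,\eps_3$:
\begin{equation*}
|K^v_{21}|^2\le Ca',
\qquad
|\eps_1K^v_{21}-\eps_3K^v_{23}|^2\le C(c'-a').
\end{equation*}

Consider the variables $F_{12}\in L^2(\cF_2)$ such that, almost surely on this event, $F_{21}=0$ if $a'=0$, and $\eps_1F_{21}=\eps_3F_{23}$ if $a'=c'$. They form a closed subspace that contains every $gK^v_{12}$ with $g\in L^\infty(\cF_1)$. This subspace therefore contains $\cV$, and so it contains $R_{12}$ by Proposition~\ref{prop_dual}. Hence $a'=0$ implies $a=0$, and $a'=c'$ implies $a=c$.
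\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem_stab} and~\ref{lem_ibp}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem_stab}]
We argue by induction on the construction of the probe. Let $u$ and $u'$ be the two values of a site probe that satisfies the claimed bound. Write:
\begin{equation*}
Au-A'u'=A(u-u')+(A-A')u'.
\end{equation*}
The first term is controlled by the induction hypothesis.

In case (ii), the second term equals $(A-A')(\ind_Iu')$, whose norm is at most $C\|A-A'\|\sqrt k$. In case (i), the same identity holds on the rows outside $J$. On the rows in $J$, we use instead that the next pattern probe has bounded coordinates, so these rows contribute at most $C\sqrt k$. In both cases, the Lipschitz property of $\varphi$ gives the bound for the next pattern probe. The step from pattern probes to site probes is symmetric, and the spins differ only on $I$.

For the observables, recall that all probes have norm at most $C\sqrt N$. Modifying one column and the corresponding spins moves each of $u$, $v$ and $Au$ by $O(1)$. Modifying one entry by $O(N^{-1/2})$ moves them by $O(N^{-1/2})$. The last claims follow from the Cauchy--Schwarz inequality.
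\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_ibp}]
Let $f$ be a test function for $\cF_n$. We work at finite $N$ and denote by $\langle\cdot\rangle$ the average over the replicas. We have:
\begin{equation*}
\E\langle fX\rangle=N^{-1}\sum_{\mu,i}\E\bigl[A_{\mu i}\langle fv_\mu u_i\rangle\bigr].
\end{equation*}
The row $\mu=1$ contributes $O(N^{-1/2})$ to each of $X$, $Y$ and $Z_l$, so we ignore it.

Fix $(\mu,i)$ with $\mu\ne1$. Let $f^0$ be $f$ computed with the entry $A_{\mu i}$ set to zero. By Lemma~\ref{lem_stab}, $f-f^0=O(N^{-1})$. Replacing $f$ by $f^0$ in every term thus changes the right-hand side by $O(N^{-1/2})$.

View $F(t)=\langle f^0v_\mu u_i\rangle$ as a function of $t=A_{\mu i}$. This variable is centered, has variance $1/N$, and satisfies $|t|\le CN^{-1/2}$. Taylor's formula gives:
\begin{equation}\label{eq_taylor}
\bigl|\E[tF(t)]-N^{-1}\E[F'(t)]\bigr|\le CN^{-3/2}\,\E\Bigl[\sup_{|t|\le CN^{-1/2}}|F''(t)|\Bigr].
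\end{equation}
We have $\partial_tH(\sigma)=\beta(A\sigma)_\mu\sigma_i$ and $\partial_t^2H(\sigma)=\beta$. Therefore:
\begin{equation}\label{eq_Fprime}
F'(t)=\bigl\langle f^0\,\partial_t(v_\mu u_i)\bigr\rangle
+\beta\Bigl\langle f^0v_\mu u_i\Bigl(\sum_{l=1}^n(A\sigma^l)_\mu\sigma^l_i-n(A\sigma^{n+1})_\mu\sigma^{n+1}_i\Bigr)\Bigr\rangle,
\end{equation}
and $|F''(t)|\le C(1+\langle(A\sigma)_\mu^2\rangle)$.

Since $|(A\sigma)_\mu|\le C\sqrt N$, moving $t$ within its range changes $H$ by at most a constant. So the same bound holds for $\sup_t|F''(t)|$, with a larger $C$ and with the right-hand side evaluated at the true value of $A_{\mu i}$. The total error coming from \eqref{eq_taylor} is then at most:
\begin{equation*}
CN^{-5/2}\sum_{\mu,i}\E\bigl[1+\langle(A\sigma)_\mu^2\rangle\bigr]=O(N^{-1/2}).
\end{equation*}
Finally, we sum \eqref{eq_Fprime} over $(\mu,i)$ and replace $f^0$ by $f$, at a cost $O(N^{-1})$. We obtain:
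\begin{equation*}
\E\langle fX\rangle=\E\Bigl\langle f\Bigl(Y+\beta\sum_{l=1}^nZ_l-\beta nZ_{n+1}\Bigr)\Bigr\rangle+O(N^{-1/2}).
\end{equation*}
We pass to the limit along the ultrafilter, and the lemma follows from the density of the test functions in $L^2(\cF_n)$.
\end{proof}

\end{document}
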